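\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\e{\epsilon}
\newcommand{\VC}{\textnormal{VC}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}
\title[Growth of homogeneous partitions]{Growth of homogeneous partitions: quasipolynomial decompositions and large blow-ups in every uniformity}
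\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a $k$-uniform hypergraph of bounded $\VC_{k-1}$-dimension. We prove that the $k$-tuples of vertices can be partitioned into $2^{O(\log^2(1/\e))}$ cylinder intersections, in such a way that all but an $\e$-fraction of the tuples lie in a cell on which $H$ has density within $\e$ of $0$ or $1$. This bounds the size of the whole decomposition, with no vertex partition left uncounted. Our decompositions are nested, meaning that each partition of the $(k-1)$-tuples may depend on the parts chosen before it. Without nesting, the size must be exponential in $1/\e$, already for $k=3$.

We deduce that a positive density of copies of a hypergraph $F$ in $H$ forces a blow-up of $F$ with parts of size $(\log n)^{1/(k-2)-o(1)}$. The exponent is optimal, and this gives the Erd\H{o}s--Hajnal-type bound conjectured by Conlon, Fox and Sudakov for all properties of finite $\VC_{k-1}$-dimension. We also prove the conjecture of Amir, Shapira and Tyomkyn that a $k$-uniform hypergraph with one forbidden induced subgraph has an almost homogeneous set of size $\Omega((\log n)^{1/(k-2)})$.
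\end{abstract}
\maketitle

\section{Introduction}

A graph of bounded VC-dimension has a vertex partition into $\e^{-O(1)}$ parts for which almost every pair of parts is almost complete or almost empty. This theorem of Alon--Fischer--Newman \cite{AFN} and Lov\'asz--Szegedy \cite{LS} is useful because the partition is small enough to allow $\e$ to shrink quickly with the number of vertices. Our aim is a decomposition of comparable size for $k$-uniform hypergraphs, which we call $k$-graphs.

The corresponding hypothesis for $k$-graphs is bounded $\VC_{k-1}$-dimension (Definition \ref{def:vc}). The corresponding building blocks are the \emph{cylinder intersections}
$$
\{x\in V^k: x_{-i}\in G_i\text{ for all }i\in[k]\},
$$
where $G_i\subseteq V^{k-1}$ and $x_{-i}$ is $x$ with its $i$th entry deleted. For $k=3$ these are the triangle sets of triads. Chernikov and Towsner \cite{CT} proved that a $k$-graph of bounded $\VC_{k-1}$-dimension is close to a union of boundedly many cylinder intersections. Their proof gives no explicit bound. Terry and Wolf \cite{TW} proved a version for $k=3$ by the regularity method.

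The quantitative theory has concentrated on $k=3$ and on regular $(t,\ell)$-decompositions. These consist of a partition of the vertices into $t$ parts and a partition of each product of two parts into $\ell$ quasirandom graphs. Terry \cite{T1} showed that finite $\VC_2$-dimension allows $\ell=\e^{-O(1)}$. She then proved in \cite{T4} that for every hereditary property the optimal $\ell$ is constant, polynomial or at least exponential, and that the last case occurs exactly when the $\VC_2$-dimension is infinite. The vertex partition is far larger. When the $\VC_2$-dimension is finite and the error function is polynomial, Gishboliner, Shapira and Wigderson \cite{GSW} bounded $t$ by a double tower, and a tower is necessary (see \cite{GSW,T2}). Related classifications appear in \cite{T3} and, for weak regularity in higher uniformity, in \cite{ST}.

We show that the entire decomposition can be made quasipolynomial. We ask for homogeneity but not for quasirandomness, and we let the partitions of the $(k-1)$-tuples depend on one another.

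\begin{definition}\label{def:nested}
A \emph{nested $\ell$-decomposition} of $\bV=V_1\times\dots\times V_k$ is a sequence of maps $\pi_k,\dots,\pi_1:\bV\to[\ell]$ such that each $\pi_i(x)$ is determined by $x_{-i}$ and $\pi_{i+1}(x),\dots,\pi_k(x)$. It is \emph{flat} if each $\pi_i(x)$ is determined by $x_{-i}$ alone. Its \emph{cells} are the nonempty fibers of $(\pi_1,\dots,\pi_k)$.

A nested decomposition of $V^k$ is \emph{$\e$-homogeneous} for a $k$-graph $H=(V,E)$ if at least $(1-\e)|V|^k$ tuples lie in cells where the proportion of edges is in $[0,\e]\cup[1-\e,1]$.
\end{definition}

There are at most $\ell^k$ cells, and each is a cylinder intersection. For $k=3$, one first partitions $V_1\times V_2$ into $\ell$ graphs. For each of these one chooses a partition of $V_1\times V_3$, and for each resulting pair of graphs one chooses a partition of $V_2\times V_3$. A $(t,\ell)$-decomposition in the sense of \cite{T4} gives a flat $t^2\ell$-decomposition with the same triads.

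\begin{definition}
For a hereditary $k$-graph property $\calH$, let $N_{\calH}(\e)$ be the least $\ell$ such that every $H\in\calH$ has an $\e$-homogeneous nested $\ell$-decomposition. Put $N_{\calH}(\e)=\infty$ if there is no such $\ell$.
\end{definition}

Our main result is the following dichotomy.

\begin{theorem}\label{thm:main}
Let $k\geq3$, and let $\calH$ be a hereditary $k$-graph property.
\begin{enumerate}
\item (Infinite) If $\VC_{k-1}(\calH)=\infty$, then $N_{\calH}(\e)=\infty$ for all sufficiently small $\e>0$.
\item (At most quasipolynomial) If $\VC_{k-1}(\calH)<\infty$, then there is $C>0$ such that
$$
N_{\calH}(\e)\leq 2^{C\log^2(1/\e)}\qquad\text{for all }0<\e\leq 1/2.
$$
\end{enumerate}
\end{theorem}

The upper bound holds for arbitrary product measures, and even for partially defined relations (Theorem \ref{thm:partial}). Its proof is elementary and uses no regularity lemma. Since the cells need not be quasirandom, it is consistent with the tower lower bound above. Giving up quasirandomness alone would not be enough, as the next statement shows.

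\begin{proposition}\label{prop:flat}
There are $c>0$ and a hereditary $3$-graph property $\calH$ with $\VC_2(\calH)\leq1$ such that, for every sufficiently small $\e>0$, there are arbitrarily large $H\in\calH$ for which every $\e$-homogeneous flat $\ell$-decomposition has $\ell\geq2^{c/\e}$.
\end{proposition}

The bound in Theorem \ref{thm:main} is small enough to produce large configurations with no errors at all. Nikiforov \cite{N} for $k=2$, and recently Mubayi \cite{M} for all $k$, proved that an $n$-vertex $k$-graph with a positive density of copies of $F$ contains a blow-up of $F$ with parts of size $\Omega((\log n)^{1/(k-1)})$. Random hypergraphs show that this is sharp. Under bounded $\VC_{k-1}$-dimension we obtain the exponent that belongs to uniformity $k-1$.

\begin{theorem}\label{thm:blowup}
For all $h\geq k\geq3$, $D\geq1$ and $\gamma>0$ there is $c>0$ such that the following holds for large $n$. Let $F$ be a $k$-graph on $[h]$, let $H$ be a $k$-graph with $\VC_{k-1}(H)<D$, and let $V_1,\dots,V_h\subseteq V(H)$ have size $n$. Suppose at least $\gamma n^h$ tuples in $V_1\times\dots\times V_h$ are induced copies of $F$. Then there are disjoint sets $U_i\subseteq V_i$ with
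$$
|U_i|\geq c\Big(\frac{\log n}{(\log\log n)^2}\Big)^{1/(k-2)}
$$
such that every tuple in $U_1\times\dots\times U_h$ is an induced copy of $F$.
\end{theorem}

This gives a jump in a Ramsey-type growth function. A \emph{homogeneous $t$-box} in $H$ is a product $U_1\times\dots\times U_k$ of disjoint $t$-sets in which all tuples or no tuples are edges. Let $Z_{\calH}(t)$ be the least $n$ such that, in every $H\in\calH$, every product of $k$ disjoint $n$-sets contains a homogeneous $t$-box.

\begin{corollary}\label{cor:jump}
Let $k\geq3$, and let $\calH$ be a hereditary $k$-graph property.
\begin{enumerate}
\item If $\VC_{k-1}(\calH)=\infty$, then $\log Z_{\calH}(t)=\Theta(t^{k-1})$.
\item If $\VC_{k-1}(\calH)<\infty$, then $\log Z_{\calH}(t)=O(t^{k-2}\log^2t)$.
\end{enumerate}
Some property in range (2) satisfies $\log Z_{\calH}(t)=\Omega(t^{k-2})$.
\end{corollary}

Conlon, Fox and Sudakov \cite{CFS} conjectured that $2^{t^{k-2+o(1)}}$ vertices force a homogeneous $t$-box in every $k$-graph with a fixed forbidden induced subgraph (see also \cite{AST}). They proved a bound of $2^{t^{2-c}}$ for $k=3$. Corollary \ref{cor:jump} gives their conjectured bound in every uniformity, under the stronger hypothesis of finite $\VC_{k-1}$-dimension.

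We do not prove that conjecture for a single forbidden subgraph. In that setting, however, our tools settle a conjecture and a question of Amir, Shapira and Tyomkyn \cite{AST}. Call a vertex set \emph{$\eta$-homogeneous} if its edge density is at most $\eta$ or at least $1-\eta$.

\begin{theorem}\label{thm:AST}
For every $k\geq3$, every $k$-graph $F$ and every $\eta>0$ there are $c=c(F,\eta)>0$ and $c'=c'(F)>0$ such that, for large $n$, every $n$-vertex $k$-graph with no induced copy of $F$ contains
\begin{enumerate}
\item an $\eta$-homogeneous set of size at least $c(\log n)^{1/(k-2)}$, and
\item a homogeneous $t$-box with $t\geq(\log n)^{1/(k-1)+c'}$.
\end{enumerate}
\end{theorem}

Part (1) is the hypergraph form of R\"odl's theorem \cite{R}. In \cite{AST} it was proved for $k=3$ and conjectured for all $k$, and the order of magnitude was shown to be best possible. Part (2) answers the question in \cite{AST} of whether the bound $2^{O(t^{k-1})}$ of Erd\H{o}s \cite{E} can be improved for such hypergraphs when $k\geq4$.

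We now describe the proof of Theorem \ref{thm:main}. A nested decomposition is a one-way protocol in the number-on-the-forehead model of Chandra, Furst and Lipton \cite{CFL}. We first ask only for constant error, but we ask for it under \emph{every} distribution whose density with respect to a product measure is at most $M$. We show that $M^{O(1)}$ cells suffice. For $k=2$, statements of this kind are due to Kremer, Nisan and Ron \cite{KNR} for product measures and to Jain and Zhang \cite{JZ} in general. Our induction on $k$ works because we change the task: we allow many colors, and we only try to name a color which the given tuple does not have. The minimax form of boosting, as in \cite{I}, then reduces the error to $\e$. Boosting has a similar role in the work of Alon, Hanneke, Holzman and Moran \cite{AHHM} on partial concept classes.

Two problems remain open.

\begin{problem}\label{prob:poly}
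Is $N_{\calH}(\e)\leq\e^{-O(1)}$ whenever $\VC_{k-1}(\calH)<\infty$?
\end{problem}

A positive answer must use that the edge relation is defined everywhere. For partial relations the exponent $2$ is optimal, already when $k=2$ (Remark \ref{rem:tight}).

\begin{problem}
For $r<k-1$, Chernikov and Towsner \cite{CT} approximate $k$-graphs of bounded $\VC_r$-dimension using $r$-ary relations. Does this theorem have a quasipolynomial nested version?
\end{problem}

\subsection{Outline}
Section \ref{sec:VC} contains the remaining definitions, and Section \ref{sec:tools} proves three lemmas. The decompositions are constructed in Section \ref{sec:UB}, which uses only the first of these lemmas. Section \ref{sec:LB} contains the lower bound constructions. The results stated above are deduced in Section \ref{sec:together}.

\subsection{Notation}
Vertex sets and color sets are finite, and $\log$ has base $2$. A property is \emph{hereditary} if it is closed under isomorphism and induced subgraphs. For a tuple $x$ and a set $S$ of indices, $x_S=(x_i)_{i\in S}$. For a $k$-graph $H=(V,E)$, define $\chi_H:V^k\to\{0,1\}$ by $\chi_H(x)=1$ if and only if $\{x_1,\dots,x_k\}\in E$. If $F$ is a $k$-graph on $[h]$, a tuple $x\in V^h$ is an \emph{induced copy of $F$} if its entries are distinct and, for each $k$-set $e\subseteq[h]$, we have $\chi_H(x_e)=1$ exactly when $e\in E(F)$. For measures, $\nu\leq M\mu$ means that $\nu(x)\leq M\mu(x)$ at every point. Shannon entropy is denoted by $\Ent$.

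\section{Predictors and $\VC_{k-1}$-dimension}\label{sec:VC}

\begin{definition}\label{def:vc}
The \emph{$\VC_{k-1}$-dimension} of a $k$-graph $H$ is the largest $D$ for which there are vertices $a_{i,j}$, for $i\in[k-1]$ and $j\in[D]$, and vertices $c_S$, for $S\subseteq[D]^{k-1}$, such that
$$
\chi_H(a_{1,j_1},\dots,a_{k-1,j_{k-1}},c_S)=1\iff(j_1,\dots,j_{k-1})\in S.
$$
For a property $\calH$, put $\VC_{k-1}(\calH)=\sup\{\VC_{k-1}(H):H\in\calH\}$.
\end{definition}

The induction requires a version with several colors. Let $\bV=V_1\times\dots\times V_k$.

\begin{definition}
A coloring $\chi:\bV\to\Sigma$ \emph{realizes} a pattern $P:[d]^k\to\Sigma$ if there are $a_{i,j}\in V_i$, not necessarily distinct, with $\chi(a_{1,j_1},\dots,a_{k,j_k})=P(j_1,\dots,j_k)$ for all $j_1,\dots,j_k\in[d]$. For a nonempty set $\Lambda\subseteq\Sigma$, we call $\chi$ \emph{$d$-rich on $\Lambda$} if it realizes every pattern $[d]^k\to\Lambda$.
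\end{definition}

\begin{observation}\label{ob:rich}
If $\VC_{k-1}(H)\geq d$, then $\chi_H$ is $d$-rich on $\{0,1\}$. If $\VC_{k-1}(H)<D$, then $\chi_H$ is not $2^{D^{k-1}}$-rich on $\{0,1\}$.
\end{observation}

For the first statement, choose one $c_S$ for each slice of the pattern. For the second, use a pattern whose slices run through all subsets of $[D]^{k-1}$.

It is convenient to regard the last map of a nested decomposition as a guess.

\begin{definition}
A function $p$ on $\bV$ is a \emph{predictor of width at most $\ell$} if there are maps $\pi_k,\dots,\pi_2$ on $\bV$, each with at most $\ell$ values, such that $\pi_i(x)$ is determined by $x_{-i}$ and $\pi_{i+1}(x),\dots,\pi_k(x)$, and $p(x)$ is determined by $x_{-1}$ and $\pi_2(x),\dots,\pi_k(x)$. We call $\pi_i$ the \emph{$i$th label} of $p$. When $k=1$, a predictor is a constant function.
\end{definition}

If $p$ itself has at most $\ell$ values, then setting $\pi_1=p$ gives a nested $\ell$-decomposition on whose cells $p$ is constant. Any function of $r$ predictors of width at most $\ell$ is a predictor of width at most $\ell^r$: take the tuple of their $i$th labels as the new $i$th label.

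\section{Tools}\label{sec:tools}

\subsection{Excluding a color}

A family $\calC\subseteq\Sigma^m$ \emph{$\Lambda$-shatters} a set $J\subseteq[m]$ if every element of $\Lambda^J$ is the restriction of a member of $\calC$. When $|\Sigma|=|\Lambda|=2$, the next lemma is the one-inclusion argument of Haussler, Littlestone and Warmuth \cite{HLW}. Related multicolor statements are used in list learning \cite{CP}.

\begin{lemma}\label{lem:exclude}
Let $d\geq1$ and $\emptyset\neq\Lambda\subseteq\Sigma$. Suppose $\calC\subseteq\Sigma^m$ does not $\Lambda$-shatter any $d$-set. Then there are maps $g_i^{\calC}:\Sigma^{[m]\setminus\{i\}}\to\Lambda$, for $i\in[m]$, such that every $\sigma\in\calC$ satisfies
$$
|\{i\in[m]:g_i^{\calC}(\sigma_{-i})=\sigma_i\}|\leq|\Lambda|(d-1).
$$
\end{lemma}

\begin{proof}
Put $q=|\Lambda|$. A \emph{line} is a pair $(i,\tau)$ with $\tau\in\Sigma^{[m]\setminus\{i\}}$. Its points are the $q$ extensions of $\tau$ whose $i$th entry lies in $\Lambda$. Let $e(\calC)$ be the number of lines all of whose points lie in $\calC$. We first prove, by induction on $m$, that
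\begin{equation}\label{eq:lines}
e(\calC)\leq(d-1)|\calC|.
\end{equation}
If $m=0$ or $d=1$, then $e(\calC)=0$. Otherwise, put $\calC_a=\{\tau\in\Sigma^{m-1}:(\tau,a)\in\calC\}$ for $a\in\Sigma$. For $j\in[q]$, let $\calD_j$ consist of those $\tau$ which lie in $\calC_a$ for at least $j$ colors $a\in\Lambda$. A line contained in $j$ of these sets $\calC_a$ is contained in each of $\calD_1,\dots,\calD_j$. Hence
$$
\sum_{a\in\Lambda}|\calC_a|=\sum_{j=1}^q|\calD_j|\qquad\text{and}\qquad\sum_{a\in\Lambda}e(\calC_a)\leq\sum_{j=1}^qe(\calD_j).
$$
Exactly $|\calD_q|$ lines of the form $(m,\tau)$ lie in $\calC$. No $\calC_a$ or $\calD_j$ can $\Lambda$-shatter a $d$-set. Moreover, $\calD_q$ cannot $\Lambda$-shatter a $(d-1)$-set $J$, since then $\calC$ would $\Lambda$-shatter $J\cup\{m\}$. By induction,
$$
e(\calC)\leq|\calD_q|+(d-2)|\calD_q|+(d-1)\Big(\sum_{j<q}|\calD_j|+\sum_{a\notin\Lambda}|\calC_a|\Big)=(d-1)|\calC|.
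$$

Inequality \eqref{eq:lines} also applies to subfamilies. So every nonempty subfamily of $\calC$ has a point lying on at most $q(d-1)$ of the lines contained in that subfamily. Delete such points one at a time, and assign each line contained in $\calC$ to the first of its points to be deleted. Each point receives at most $q(d-1)$ lines.

If $(i,\tau)$ is contained in $\calC$, let $g_i^{\calC}(\tau)$ be the $i$th entry of its assigned point. Otherwise, let $g_i^{\calC}(\tau)$ be the $i$th entry of one of its points outside $\calC$. If $\sigma\in\calC$ and $g_i^{\calC}(\sigma_{-i})=\sigma_i$, then $(i,\sigma_{-i})$ was assigned to $\sigma$. The lemma follows.
\end{proof}

\subsection{Blowing up a random tuple}

Let $V_1,\dots,V_h$ be sets of size $n$, not necessarily disjoint. An \emph{array} is a family $X=(X_{i,a})_{i\in[h],a\in[t]}$ with $X_{i,a}\in V_i$. Its \emph{transversals} are the tuples $(X_{1,a_1},\dots,X_{h,a_h})$. It is \emph{degenerate} if it has fewer than $ht-t/2$ distinct entries. In a nondegenerate array, deleting at most $t/2$ positions makes all the entries distinct.

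The next lemma is proved by repeatedly cloning a vertex, in the spirit of Zykov symmetrization. When the labels $f_j$ record the edges of a $k$-graph, it recovers Mubayi's theorem \cite{M}. Our applications need two further features: a label may depend on earlier labels, and every transversal remains uniformly distributed.

\begin{lemma}\label{lem:clone}
Let $f_1,\dots,f_s$ be functions on $V_1\times\dots\times V_h$, and let $S_1,\dots,S_s\subseteq[h]$ be nonempty. Suppose $f_j(x)$ is determined by $x_{S_j}$ and $f_1(x),\dots,f_{j-1}(x)$. Let $\kappa_j=\Ent(f_j(x))$ for uniform $x$. If $t\geq1$ and $n\geq(4^hht)^2$, then there is a random array $X$ such that
\begin{enumerate}[(a)]
\item each transversal is uniformly distributed on $V_1\times\dots\times V_h$;
\item with probability one, each $f_j$ is constant on the transversals of $X$;
\item $\displaystyle\PP(X\text{ is degenerate})\leq\frac{4}{\log n}\Big(1+hs\sum_{j=1}^st^{|S_j|-1}\kappa_j\Big)$.
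\end{enumerate}
\end{lemma}

\begin{proof}
Begin with independent uniform entries. For $j=1,\dots,s$ in turn, and for each $i\in S_j$ in turn, perform the following operation on the current array $X$.

Let $Y$ consist of all rows other than row $i$. Let $A\in[t]$ be uniform and independent of $X$, and put $v=X_{i,A}$. Let $T=T(v,Y)$ be the table of values of $(f_1,\dots,f_j)$ on all tuples formed from $v$ and one entry of each row of $Y$. Form $X'$ by replacing row $i$ with $t$ conditionally independent samples from the law of $v$ given $(Y,T)$.

Each pair $(X'_{i,a},Y)$ has the same law as $(v,Y)$, so (a) is preserved. Also $T(X'_{i,a},Y)=T$ for every $a$. Consequently, if $f_1,\dots,f_{j-1}$ were constant on transversals, they remain so. Likewise, if $f_j$ did not depend on the choice of entry in some other row, this remains true. In addition, $f_j$ no longer depends on the choice of entry in row $i$. Once all $i\in S_j$ have been treated, $f_j$ is therefore constant on transversals, because it is determined by $x_{S_j}$ and the earlier labels. This proves (b).

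We next bound the loss of entropy. In the operation above, $T$ is determined by the common values of $f_1,\dots,f_{j-1}$ and by $t^{|S_j|-1}$ values of $f_j$. Each of these is a label of a uniformly distributed tuple, so
$$
\Ent(T)\leq\kappa_1+\dots+\kappa_{j-1}+t^{|S_j|-1}\kappa_j.
$$
Furthermore,
\begin{align*}
\Ent(X')&\geq\Ent(Y)+t\Ent(v\mid Y,T)\\
&\geq\Ent(Y)+t\Ent(v\mid Y,A)-t\Ent(T)\\
&=\Ent(Y)+\sum_{a=1}^t\Ent(X_{i,a}\mid Y)-t\Ent(T)\ \geq\ \Ent(X)-t\Ent(T).
\end{align*}
Summing over the operations, the final array satisfies
$$
\Delta:=ht\log n-\Ent(X)\leq hs\sum_{j=1}^st^{|S_j|}\kappa_j.
$$

In a degenerate array, more than $t/2$ positions repeat an earlier entry. The number of degenerate arrays is thus at most $2^{ht}(ht/n)^{t/2}n^{ht}\leq n^{ht-t/4}$. If $\beta$ is the probability that $X$ is degenerate, it follows that $\Ent(X)\leq1+ht\log n-\beta(t/4)\log n$. Hence $\beta\leq4(1+\Delta)/(t\log n)$, which gives (c).
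\end{proof}

\subsection{Labels from a forbidden induced subgraph}

The last lemma is needed only for Theorem \ref{thm:AST}. It uses the familiar method of regularizing by an entropy increment and by types over a random sample (compare \cite{Tao1,Tao2}).

\begin{lemma}\label{lem:labels}
Let $F$ be a $k$-graph with at least $k$ vertices, and let $w\geq k$. There are $h\geq w$ and $A\geq1$ such that the following holds for all $0<\delta\leq1/50$. Suppose $H=(V,E)$ has no induced copy of $F$ and $|V|\geq\delta^{-A}$. Then there exist
\begin{itemize}
\item a function $\tau_S$ on $V^h$ for each $(k-1)$-set $S\subseteq[h]$, depending only on $x_S$ and taking at most $2^{\delta^{-A}}$ values;
\item a set $\calG$ of values of $\tau=(\tau_S)_S$; and
\item a $w$-set $W(\alpha)\subseteq[h]$ and a bit $b(\alpha)$ for each $\alpha\in\calG$,
\end{itemize}
such that a uniform $x\in V^h$ satisfies $\PP(\tau(x)\in\calG)\geq1/2$ and $\EE\err(x)\leq8\delta$. Here $\err(x)=0$ if $\tau(x)\notin\calG$, and otherwise $\err(x)$ is the proportion of $k$-sets $e\subseteq W(\tau(x))$ with $\chi_H(x_e)\neq b(\tau(x))$.
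\end{lemma}

\begin{proof}
Let $f=|V(F)|$. Choose $h$ so that every $3$-coloring of the $k$-subsets of $[h]$ has a monochromatic set of size $\max\{f,w\}$. Put
$$
\rho=\delta^{\binom fk},\qquad\xi=\rho/8,\qquad\theta=\xi^2/h^k.
$$
Let $x\in V^h$ and $z\in V^m$ be independent and uniform, with $m$ to be chosen. Let $\tau_S$ record the value of $\chi_H$ on every $k$ terms of the list $(x_S,z)$, and put $T=(z,(\tau_S)_S)$. For each $k$-set $e\subseteq[h]$, put $E_e=\chi_H(x_e)$ and $T_e=(z,(\tau_S)_{S\subset e})$.

The quantity $a(m)=\Ent(E_e\mid T_e)$ does not depend on $e$, lies in $[0,1]$, and is nonincreasing in $m$. We may therefore fix $m\leq h/\theta$ with $a(m)-a(m+h)\leq\theta$. If $z$ is extended by $x_{[h]\setminus e}$, the resulting version of $T_e$ determines $T$ and all $E_{e'}$ with $e'\neq e$. Hence
$$
\Ent\big(E_e\mid T,(E_{e'})_{e'\neq e}\big)\geq a(m)-\theta.
$$
Let $p_e=\PP(E_e=1\mid T_e)$, and let $Q_T$ be the law of independent bits with means $p_e$. The expected Kullback--Leibler divergence of the conditional law of $(E_e)_e$ given $T$ from $Q_T$ equals
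$$
\sum_e\Ent(E_e\mid T_e)-\Ent((E_e)_e\mid T).
$$
By the chain rule this is at most $h^k\theta=\xi^2$. By the inequalities of Pinsker and Jensen, the expected total variation distance between the two laws is at most $\xi$.

Let $\calB$ be the event, determined by $T$, that some $f$-subset of $[h]$ has $p_e\in[\delta,1-\delta]$ for all its $k$-subsets $e$. On $\calB$, choose such a set. Under $Q_T$ it carries the edge pattern of $F$ with probability at least $\rho$. Under the true law this can happen only if $x$ has a repeated entry. For $A$ large enough, therefore,
$$
\rho\,\PP(\calB)\leq h^2/|V|+\xi\leq\rho/4.
$$
Outside $\calB$, the choice of $h$ gives a $w$-set $W$ on which either all $p_e<\delta$ or all $p_e>1-\delta$. Put $b=0$ in the first case and $b=1$ in the second. Both $W$ and $b$ are functions of $T$. Define $\err$ using them, with $\err=0$ on $\calB$. Comparison with $Q_T$ gives $\EE\err\leq\delta+\xi\leq2\delta$.

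By Markov's inequality we can fix $z$ so that $\PP(\calB\mid z)\leq1/2$ and $\EE(\err\mid z)\leq8\delta$. Let $\calG$ be the set of values of $\tau$ for which $\calB$ then fails. Each $\tau_S$ consists of at most $(m+k)^k$ bits, and this is at most $\delta^{-A}$ for a suitable $A=A(F,w)$.
\end{proof}

\section{Upper bounds}\label{sec:UB}

The central step is the following proposition. The measure $\nu$ need not have any product structure, and the predictor is asked to \emph{avoid} the true color.

\begin{proposition}\label{prop:eliminate}
For all integers $k,d,s\geq1$ and all $0<\delta\leq1$ there is $C=C(k,d,s,\delta)$ with the following property. Let $\bV=V_1\times\dots\times V_k$, let $|\Sigma|\leq s$, and let $\emptyset\neq\Lambda\subseteq\Sigma$. Suppose $\chi:\bV\to\Sigma$ is not $d$-rich on $\Lambda$. Let $\mu$ be a product probability measure on $\bV$, let $M\geq2$, and let $\nu\leq M\mu$ be a probability measure. Then there is a predictor $p:\bV\to\Lambda$ of width at most $M^C$ such that
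$$
\nu(\{x:p(x)=\chi(x)\})\leq\delta.
$$
\end{proposition}

\begin{proof}
We use induction on $k$, for all values of the other parameters at once. If $k=1$, some color in $\Lambda$ is not attained by $\chi$, since otherwise every pattern would be realized. Let $p$ be constantly equal to this color.

Let $k\geq2$. Write $x=(y,v)$ with $y\in\bV'=V_1\times\dots\times V_{k-1}$ and $v\in V_k$, and write $\mu=\mu'\times\mu_k$. Put
$$
\eta=\delta/5,\qquad m=\lceil sd/\eta\rceil,\qquad Q=M/\eta,\qquad M'=2MQ^m/\eta.
$$

\medskip\noindent\emph{Step 1: repeating the last coordinate.}
Let $\nu'$ be the marginal of $\nu$ on $\bV'$. The points $y$ with $\nu'(y)<\eta\mu'(y)$ have total $\nu'$-measure at most $\eta$. Let $\tilde\nu$ be $\nu$ conditioned on $y$ not being such a point, and let $\tilde\nu'$ be its marginal. It suffices to find $p$ with $\tilde\nu(p=\chi)\leq4\eta$.

We have $\tilde\nu'\leq2M\mu'$. For $y$ in the support of $\tilde\nu'$, the conditional law $\nu_y$ of $v$ given $y$ satisfies
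\begin{equation}\label{eq:Q}
\nu_y(v)=\frac{\nu(y,v)}{\nu'(y)}\leq Q\mu_k(v).
\end{equation}
Choose $y$ according to $\tilde\nu'$, and then choose $z=(z_1,\dots,z_m)$ according to $\nu_y^m$. The joint law satisfies $\PP(y,z)\leq2MQ^m\mu'(y)\mu_k^m(z)$. Call $z$ \emph{typical} if $\PP(z)>0$ and $\PP(z)\geq\eta\mu_k^m(z)$. Then $z$ is typical with probability at least $1-\eta$. For typical $z$, the conditional law $\nu^z$ of $y$ given $z$ satisfies $\nu^z\leq M'\mu'$.

\medskip\noindent\emph{Step 2: the induction hypothesis.}
For $z\in V_k^m$ and a $d$-set $J\subseteq[m]$, define
$$
\chi_{z,J}:\bV'\to\Sigma^J,\qquad\chi_{z,J}(y)=(\chi(y,z_j))_{j\in J}.
$$
This coloring is not $d$-rich on $\Lambda^J$. Indeed, a pattern $P:[d]^k\to\Lambda$ can be read as a pattern $[d]^{k-1}\to\Lambda^J$. A realization of the latter by $\chi_{z,J}$, together with the vertices $(z_j)_{j\in J}$, is a realization of $P$ by $\chi$.

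Let $C'=C(k-1,d,s^d,\eta/m^d)$ and $\ell'=\lfloor(M')^{C'}\rfloor$. For each typical $z$ and each $J$, induction gives a predictor $p_{z,J}:\bV'\to\Lambda^J$, with labels in $[\ell']$, such that
$$
\nu^z(p_{z,J}=\chi_{z,J})\leq\eta/m^d.
$$
For all other $z$, let $p_{z,J}$ be any constant function with value in $\Lambda^J$. Define
\begin{align*}
\sigma=\sigma(y,z)&=(\chi(y,z_j))_{j\in[m]},\\
\calC=\calC(y,z)&=\{\sigma'\in\Sigma^m:\sigma'_J\neq p_{z,J}(y)\text{ for every $d$-set }J\subseteq[m]\}.
\end{align*}
A union bound gives $\PP(\sigma\notin\calC)\leq2\eta$.

\medskip\noindent\emph{Step 3: leaving out one vertex.}
By its definition, $\calC$ does not $\Lambda$-shatter any $d$-set. For every such family fix maps $g_i^{\calC}$ as in Lemma \ref{lem:exclude}. Then
$$
\frac1m\sum_{i=1}^m\PP\big(g_i^{\calC}(\sigma_{-i})=\sigma_i\big)\leq2\eta+\frac{sd}m\leq3\eta.
$$
Fix an index $i$ for which
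\begin{equation}\label{eq:guess}
\PP\big(g_i^{\calC(y,z)}(\sigma(y,z)_{-i})=\chi(y,z_i)\big)\leq3\eta.
\end{equation}

\medskip\noindent\emph{Step 4: choosing the other vertices from a short list.}
The pair $(y,z_i)$ has law $\tilde\nu$, so we may identify $z_i$ with $v$. We now generate $z_{-i}$ from $y$ by rejection sampling. Let $(y,v)$ have law $\tilde\nu$. Independently, take independent random variables $u^1,u^2,\dots$ with law $\mu_k^{m-1}$ and $\theta_1,\theta_2,\dots$ uniform in $[0,1]$. Let $a(y)$ be the first index $a$ with
$$
\theta_a\leq\frac{\nu_y^{m-1}(u^a)}{Q^{m-1}\mu_k^{m-1}(u^a)}.
$$
The right side is at most $1$ by \eqref{eq:Q}. Given $(y,v)$, each index is accepted with probability $Q^{1-m}$, and $u^{a(y)}$ has law $\nu_y^{m-1}$. Setting
\begin{equation}\label{eq:z}
z_i=v,\qquad z_{-i}=u^{a(y)}
\end{equation}
therefore reproduces the law of $(y,z)$ from Step 1.

Put $N=\lceil Q^{m-1}/\eta\rceil$. By Markov's inequality, $\PP(a(y)>N)\leq\eta$. We may thus fix the values of all $u^a$ and $\theta_a$ so that the following holds: outside a set of pairs $(y,v)$ of $\tilde\nu$-measure at most $4\eta$, we have $a(y)\leq N$ and the event in \eqref{eq:guess} fails. Wherever $a(y)$ is undefined or exceeds $N$, reset it to $1$. Now \eqref{eq:z} defines $z=z(x)$ for every $x=(y,v)\in\bV$, and the function
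$$
p(x)=g_i^{\calC(y,z)}(\sigma(y,z)_{-i})
$$
satisfies $\tilde\nu(p=\chi)\leq4\eta$.

\medskip\noindent\emph{Step 5: $p$ is a predictor.}
Let $\pi_k(x)=(a(y),\sigma(y,z)_{-i})$. This depends only on $y=x_{-k}$ and has at most $Ns^m$ values. The tuple $z$ is determined by $\pi_k(x)$ and $v$, and $v$ is an entry of $x_{-r}$ for every $r<k$.

For $2\leq r\leq k-1$, let $\pi_r(x)$ list the $r$th labels at $y$ of the predictors $p_{z,J}$, over all $J$. It has at most $(\ell')^{m^d}$ values. It is determined by $z$, $y_{-r}$ and $\pi_{r+1}(x),\dots,\pi_{k-1}(x)$, and hence by $x_{-r}$ and $\pi_{r+1}(x),\dots,\pi_k(x)$. In the same way, $x_{-1}$ and $\pi_2(x),\dots,\pi_k(x)$ determine every value $p_{z,J}(y)$, and so they determine $\calC(y,z)$. Since $\pi_k(x)$ also records $\sigma(y,z)_{-i}$, they determine $p(x)$.

Thus $p$ has width at most $\max\{Ns^m,(M')^{C'm^d}\}$. As $M\geq2$, this is at most $M^C$ for some $C=C(k,d,s,\delta)$.
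\end{proof}

We now amplify the accuracy. The symbol $*$ marks tuples on which any prediction is acceptable.

\begin{theorem}\label{thm:partial}
For all $k\geq2$ and $d\geq1$ there is $C>0$ such that the following holds. Suppose $\chi:\bV\to\{0,1,*\}$ is not $d$-rich on $\{0,1\}$. Let $\mu$ be a product probability measure on $\bV=V_1\times\dots\times V_k$, and let $0<\e\leq1/2$. Then there is a predictor $p:\bV\to\{0,1\}$ of width at most $2^{C\log^2(1/\e)}$ with
$$
\mu(\{x:\chi(x)\neq *\text{ and }p(x)\neq\chi(x)\})\leq\e.
$$
\end{theorem}

\begin{proof}
Say that $p$ \emph{errs} at $x$ if $\chi(x)=1-p(x)$. Put $M=2/\e$ and $C_0=C(k,d,3,1/4)$. Let $\mathcal P$ be the finite set of predictors $\bV\to\{0,1\}$ of width at most $M^{C_0}$. Apply Proposition \ref{prop:eliminate} with $\Lambda=\{0,1\}$ and complement the predictor. This shows that for each probability measure $\nu\leq M\mu$, some member of $\mathcal P$ errs with $\nu$-probability at most $1/4$.

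These measures form a compact convex set. By the minimax theorem, there is a random predictor $\mathbf p\in\mathcal P$ such that
$$
\sum_x\nu(x)\,\PP(\mathbf p\text{ errs at }x)\leq1/4\qquad\text{for every probability measure }\nu\leq M\mu.
$$
Let $B$ be the set of $x$ at which $\mathbf p$ errs with probability greater than $1/4$. If $\mu(B)\geq1/M$, then $\nu=\mu(\,\cdot\mid B)$ contradicts the last display. Hence $\mu(B)<\e/2$.

Let $r$ be the least odd integer with $r\geq8\ln(2/\e)$, and take the majority vote of $r$ independent copies of $\mathbf p$. By Hoeffding's inequality, the vote errs at any given $x\notin B$ with probability at most $e^{-r/8}\leq\e/2$. Some outcome therefore errs on a set of $\mu$-measure at most $\e$. It is a predictor of width at most $M^{C_0r}=2^{O(\log^2(1/\e))}$.
\end{proof}

\section{Lower bounds}\label{sec:LB}

\subsection{Infinite dimension}

We first observe that random patterns occur in every property of infinite dimension. The obstruction in Proposition \ref{prop:infinite} is a form of the converse in \cite{CT}.

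\begin{observation}\label{ob:random}
Let $k\geq3$, and let $\calH$ be hereditary with $\VC_{k-1}(\calH)=\infty$. With probability $1-o(1)$, a uniformly random pattern $P:[n]^k\to\{0,1\}$ is realized, using $kn$ distinct vertices, in a member of $\calH$ with exactly $kn$ vertices.
\end{observation}

\begin{proof}
Every pattern is realized in some member of $\calH$, by Observation \ref{ob:rich}. With probability $1-o(1)$, any two parallel slices of $P$ differ, and any values of two coordinates extend to a point where $P=1$. In that case all vertices in a realization are distinct, and we pass to the induced subgraph on them.
\end{proof}

\begin{proposition}\label{prop:infinite}
If $k\geq3$ and $\calH$ is hereditary with $\VC_{k-1}(\calH)=\infty$, then $N_{\calH}(\e)=\infty$ for $\e\leq k^{-k}/8$, and $\log Z_{\calH}(t)=\Omega(t^{k-1})$.
\end{proposition}

\begin{proof}
Take $P$ as in Observation \ref{ob:random}, realized in $H$, and fix $\ell$. An $\e$-homogeneous nested $\ell$-decomposition for $H$ gives a Boolean function, constant on cells, which differs from $P$ on at most $2\e(kn)^k\leq n^k/4$ points of $[n]^k$. Only $2^{O_{k,\ell}(n^{k-1})}$ Boolean functions on $[n]^k$ are constant on the cells of some nested $\ell$-decomposition. Each is this close to $P$ with probability at most $e^{-n^k/8}$. So for large $n$, some $H$ has no such decomposition.

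For the second claim, take $n=\lfloor2^{t^{k-1}/(2k)}\rfloor$. The expected number of homogeneous $t$-boxes of $P$ is at most $n^{kt}2^{1-t^k}=o(1)$.
\end{proof}

\subsection{Finite dimension}

The next example is of the same kind as those in \cite{R,CFS,AST}. It shows that the exponents in Theorem \ref{thm:blowup} and Corollary \ref{cor:jump}(2) are optimal.

\begin{proposition}\label{prop:parity}
For each $k\geq3$ there is a hereditary $k$-graph property $\calH$ with $\VC_{k-1}(\calH)<3$ and $\log Z_{\calH}(t)=\Omega(t^{k-2})$.
\end{proposition}

\begin{proof}
Let $\calH$ consist of the $k$-graphs whose edges are the $k$-sets containing an odd number of edges of some $(k-1)$-graph $G$. Consider a pattern on $[3]^k$ which equals $1$ at exactly one point of $[2]^k$ and at every point outside $[2]^k$. In a realization, vertices from different coordinates would be distinct. The number of edges in the box corresponding to $[2]^k$ would then be even, because every $(k-1)$-tuple is counted twice. So this pattern is not realized, and $\VC_{k-1}(\calH)<3$.

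Now take $G$ uniformly at random on $k$ disjoint sets of size $n=\lfloor2^{t^{k-2}/(2k)}\rfloor$. In a given $t$-box, the $t^{k-1}$ tuples through one fixed vertex are edges independently with probability $1/2$. The expected number of homogeneous $t$-boxes in the product of the $k$ sets is therefore at most $n^{kt}2^{1-t^{k-1}}=o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
Take a projective plane of prime order $q$, with $N=q^2+q+1$ points and $N$ lines. Let $I$ be its set of $N(q+1)$ incident pairs. Let $X,Y,Z$ be disjoint sets of the same size, consisting respectively of equally many copies of each subset of $I$, of each point, and of each line. Make $\{x,y,z\}$ an edge when $(y,z)\in x$. Let $\calH$ be the hereditary closure of all these $3$-graphs.

Suppose $\VC_2(\calH)\geq2$. Then some $2\times2\times2$ box in one of these $3$-graphs has exactly seven edges. Its three sides must lie one in each of $X,Y,Z$, and the two vertices on a side cannot be copies of the same object. Any two vertices on different sides lie in an edge. This gives two distinct points on two distinct lines, which is impossible.

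Let $\e\leq1/(540(q+1))$, and suppose one of the $3$-graphs built from $q$ has an $\e$-homogeneous flat $\ell$-decomposition. There is a Boolean function $p$, constant on cells, which is wrong on at most a $54\e$-fraction of $X\times Y\times Z$. By averaging, we can choose one copy of each point and line, forming sets $Y_0$ and $Z_0$, so that the same bound holds on $X\times Y_0\times Z_0$. Since $54\e N^2\leq|I|/10$, at least half of the subsets of $I$ lie within Hamming distance $|I|/5$ of some $p(x,\cdot,\cdot)$, restricted to the incident pairs in $Y_0\times Z_0$.

By flatness, this restriction is determined by the $2N$ labels of the pairs $(x,y)$ and $(x,z)$ with $y\in Y_0$ and $z\in Z_0$. A Hamming ball of radius $|I|/5$ has at most $2^{3|I|/4}$ elements. Hence $\ell^{2N}2^{3|I|/4}\geq2^{|I|-1}$, and so $\ell\geq2^{q/8}$. Choosing a prime $q$ of order $1/\e$ completes the proof.
\end{proof}

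\begin{remark}\label{rem:tight}
The exponent $2$ in Theorem \ref{thm:partial} cannot be lowered when $k=2$. By \cite{AHHM}, there are families of partial functions $[m]\to\{0,1,*\}$ of VC-dimension $1$ such that any family of total functions containing an extension of each member has size at least $m^{(\log m)^{1-o(1)}}$. Take such a family as $V_1$, put $V_2=[m]$ and $\chi(f,j)=f(j)$, and use uniform measures with $\e=1/(2m)$. A predictor of width $\ell$ supplies $\ell$ total functions which extend at least half of the family. Repeating on the remaining members extends all of them within $2m$ rounds. So the width must in general be at least $2^{(\log(1/\e))^{2-o(1)}}$.
\end{remark}

\section{Putting the pieces together}\label{sec:together}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) is contained in Proposition \ref{prop:infinite}. For (2), Observation \ref{ob:rich} gives a $d$ such that no $\chi_H$ with $H\in\calH$ is $d$-rich on $\{0,1\}$. Apply Theorem \ref{thm:partial} to $\chi_H$, with the uniform measure and with error $\e^2$. Setting $\pi_1=p$ gives a nested $2^{O(\log^2(1/\e))}$-decomposition. By Markov's inequality, the cells on which $p$ is wrong on more than an $\e$-fraction of the tuples cover at most an $\e$-fraction of all tuples. Since $p$ is constant on each cell, the decomposition is $\e$-homogeneous.
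\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blowup}]
For a constant $0<c_0<1$ to be chosen, put
$$
t=\Big\lfloor c_0\Big(\frac{\log n}{(\log\log n)^2}\Big)^{1/(k-2)}\Big\rfloor,\qquad\e=\frac{\gamma}{4h^kt^k}.
$$
For each $k$-set $e\subseteq[h]$, Theorem \ref{thm:partial} gives a predictor $p_e$ on $\prod_{i\in e}V_i$, of width $2^{O((\log\log n)^2)}$, which differs from $\chi_H$ on at most an $\e$-fraction of the tuples. The implied constants in this proof do not depend on $c_0$.

For each $e$ in turn, list the labels $\pi_k,\dots,\pi_2$ of $p_e$, followed by $p_e$ itself. Regard these as $k\binom hk$ functions on $V_1\times\dots\times V_h$. They satisfy the hypothesis of Lemma \ref{lem:clone}, with $|S_j|=k-1$ and $\kappa_j=O((\log\log n)^2)$. Let $X$ be the resulting array. By (c),
$$
\PP(X\text{ is degenerate})=O\Big(\frac{t^{k-2}(\log\log n)^2}{\log n}\Big)\leq\frac\gamma4
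$$
if $c_0$ is small enough. By (a) and a union bound, the probability that some $p_e$ is wrong on some tuple with one entry from each row in $e$ is at most $\binom hkt^k\e\leq\gamma/4$. Also by (a), the transversal $(X_{1,1},\dots,X_{h,1})$ is an induced copy of $F$ with probability at least $\gamma$.

Hence there is a nondegenerate outcome, satisfying (b), in which all these predictions are correct and one transversal is an induced copy of $F$. Each $p_e$ is constant on transversals, so every transversal has the edge pattern of $F$. Deleting repeated entries leaves disjoint sets $U_i\subseteq V_i$ of size at least $t/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:jump}]
The lower bounds are Propositions \ref{prop:infinite} and \ref{prop:parity}. For the upper bound in (2), apply Theorem \ref{thm:blowup} with $h=k$ and $\gamma=1/2$, taking $F$ to be an edge or a nonedge, whichever is more frequent. The upper bound in (1) is due to Erd\H{o}s \cite{E}. It also follows from Lemma \ref{lem:clone} with $h=k$ and the single label $\chi_H$.
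\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AST}]
We may assume that $|V(F)|\geq k$ and $\eta\leq1$. Let $H$ be an $n$-vertex $k$-graph with no induced copy of $F$. In both applications of Lemma \ref{lem:clone}, every $V_i$ is $V(H)$.

For (1), put $\delta=\eta/50$ and $w=\lceil k^2/\delta\rceil$, and apply Lemma \ref{lem:labels}. Apply Lemma \ref{lem:clone} to the labels $\tau_S$, with $t=\lfloor c_0(\log n)^{1/(k-2)}\rfloor$. If $c_0=c_0(F,\eta)$ is small enough, the array is degenerate with probability at most $1/6$. The average of $\err$ over the transversals has expectation at most $8\delta$, so it exceeds $48\delta$ with probability at most $1/6$. The common value $\alpha$ of $\tau$ lies in $\calG$ with probability at least $1/2$. We can therefore fix a nondegenerate outcome with $\alpha\in\calG$ and with average error at most $48\delta$.

Consider the $wt$ positions in the rows indexed by $W(\alpha)$. Among their $k$-subsets, the proportion meeting some row twice is at most $\binom k2/w\leq\delta$. Among the others, the proportion on which $\chi_H\neq b(\alpha)$ is the average of $\err$, and so is at most $48\delta$. Deleting at most $t/2$ positions makes the entries distinct, and it destroys at most a proportion $k/(2w)\leq\delta$ of the $k$-subsets. We are left with at least $t$ vertices, and the proportion of their $k$-subsets with $\chi_H\neq b(\alpha)$ is at most $49\delta/(1-\delta)\leq\eta$.

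For (2), take $h$ and $A$ from Lemma \ref{lem:labels} with $w=k$. For a small constant $c'>0$, put
$$
t=2\big\lceil(\log n)^{1/(k-1)+c'}\big\rceil,\qquad\delta=t^{-1/(A+1)},
$$
and apply that lemma with this $\delta$. Now $\err$ takes only the values $0$ and $1$. For each $k$-set $e\subseteq[h]$, let $\err_e(x)$ be the indicator that $\err(x)=1$ and $W(\tau(x))=e$. It is determined by $x_e$ and $\tau(x)$. It equals $1$ with probability at most $8\delta$, so its entropy is $O(\delta\log(1/\delta))$.

Apply Lemma \ref{lem:clone} to the labels $\tau_S$, followed by the labels $\err_e$. The array is degenerate with probability
$$
O\Big(\frac{t^{k-2}\delta^{-A}+t^{k-1}\delta\log(1/\delta)}{\log n}\Big)=O\Big(\frac{t^{k-1-1/(A+1)}\log t}{\log n}\Big),
$$
which is $o(1)$ if $c'=c'(F)$ is small enough. With probability at least $1/2-8\delta$, the first transversal has $\tau=\alpha$ for some $\alpha\in\calG$ and has $\err=0$. By (b), the same is then true of every transversal. In a nondegenerate outcome of this kind, the rows indexed by $W(\alpha)$ contain a homogeneous $(t/2)$-box.
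\end{proof}

\end{document}
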